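\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\f}{{\mathfrak f}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\el}{{\mathfrak l}}
\newcommand{\ep}{\epsilon}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\sX}{{\mathsf X}}
\newcommand{\sY}{{\mathsf Y}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\sO}{{\mathsf O}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

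\title[Elliptic difference equations at cubic points]
{Elliptic difference equations at cubic points: non-Abelian complex multiplication and the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study linear difference equations with elliptic coefficients that are fixed by the element of $\mathrm{SL}(3,\Z)$ given by a unit of a complex cubic field. The unit behaves like a Frobenius map. For every irreducible equation of rank at most three, its normalized local eigenvalues are algebraic units. On cohomology it acts by matrices of elliptic hypergeometric integrals, for which we prove a trace formula, a functional equation and the Riemann hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

An elliptic difference equation of rank $n$ is a linear system
\begin{equation}\label{e-de}
F(z+p)=R(z)F(z),
\end{equation}
where $R$ is an invertible $n\times n$ matrix of elliptic functions with periods $1,\tau$. For $n=1$ it is solved by products of the elliptic gamma function \cite{Rui}
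\[
\Gamma(z,\tau,p)=\prod_{j,k\geq0}\frac{1-e^{2\pi i((j+1)\tau+(k+1)p-z)}}{1-e^{2\pi i(j\tau+kp+z)}}.
\]
This function is modular for the group $\mathrm{SL}(3,\Z)$ of changes of basis of $L=\Z+\Z\tau+\Z p$, see \cite{FV2}.

The symmetry persists in higher rank. The qKZB equations are solved by integrals of a product of gamma functions against two weight functions, one with modulus $\tau$ and one with modulus $p$. Their monodromy is given by the same equations with $\tau$ and $p$ exchanged \cite{FTV}; see \cite{Kr} for the general system \eqref{e-de}. Felder and Varchenko \cite{FV1} used these integrals as the kernel of a heat operator relating $\tau$ to $\tau+p$. They proposed to regard them as a non-Abelian analogue of the gamma function, and proved the corresponding $\mathrm{SL}(3,\Z)$ identities for one-dimensional integrals \cite{FV3}.

Modular objects tend to take arithmetic values at fixed points of the modular group. For $\mathrm{SL}(2,\Z)$ this is the theory of complex multiplication. For $\mathrm{SL}(3,\Z)$ one obtains a fixed point when $L$ is an ideal of a complex cubic field $K$, since a unit $\ep$ of $K$ then acts on $L$. Bergeron, Charollois and Garc\'ia \cite{BCG} conjectured that suitable products of values of $\Gamma$ at such points are units in class fields of $K$. Further results on their conjecture are in \cite{G,Mor,Z}. For the quantum dilogarithm and real quadratic fields, Radchenko and Wheeler \cite{RW} proved algebraicity by turning an integral identity into an identity between finite sums. These works concern scalar functions.

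Here we treat the non-Abelian case. Suppose that $\ep$ carries the equation \eqref{e-de} to an isomorphic one. The isomorphism is given by transcendental matrices, and it has eigenvalues at every periodic point of $\ep$ on $\C/L$. We call them multipliers. It also acts on a finite dimensional cohomology space, by a matrix of contour integrals. We prove three results.

First, the situation is formally that of a local system on a curve over a finite field. In every rank there are a trace formula, a product formula for the determinant, and a functional equation (Theorem \ref{t-trace}).

Second, the normalized multipliers of \emph{every} irreducible equation of rank two or three are algebraic units (Theorem \ref{t-three}). No rigidity and no integral representation is assumed. The corresponding algebraicity statement for $\ell$-adic sheaves is part of a conjecture of Deligne \cite{D}, proved by Drinfeld in rank two and by Lafforgue \cite{Laf} in general.

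Third, the Riemann hypothesis holds in every rank (Theorem \ref{t-RH}). If the multipliers have absolute value one above the real place of $K$, then the eigenvalues on cohomology have absolute value $|\ep|^{-1/2}$ there. In particular, matrices of elliptic hypergeometric integrals of arbitrary size have eigenvalues that are algebraic units with this property.

Two natural statements are not proved. We do not obtain algebraicity for arbitrary equations of rank four or more. Nor do we determine the archimedean absolute values of the multipliers of an arbitrary equation of rank two or three.

The definitions and results are in Sect.~\ref{s-2}, and the trace formula is proved in Sect.~\ref{s-3}. The two main theorems are proved by twisting with equations of rank one. We therefore need to know that gamma values of the kind considered in \cite{BCG} are units, and Sect.~\ref{s-4} contains a proof in the form required. Ranks two and three are treated in Sect.~\ref{s-5}, and the Riemann hypothesis in Sect.~\ref{s-6}.

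Several ideas come from elsewhere. The passage from integrals to finite sums is modelled on \cite{RW}. We read it as a fixed point formula in the sense of \cite{AB}, on the three-dimensional torus attached to a difference equation in \cite{Moc}. The identities of Sect.~\ref{s-4} are finite analogues of the transformations and inversions of type $A$ in \cite{Ra,SW}. Their correction terms are suggested by the counting of representations of quivers with potential \cite{KS}. Sect.~\ref{s-5} is inspired by the converse theorem for $\mathrm{GL}(3)$ \cite{JPS}. Sect.~\ref{s-6} adapts the arguments of Deligne \cite{D} and Laumon \cite{Lau}.

\section{Difference equations with complex multiplication}\label{s-2}

\subsection{Modules}
Let $K\subset\C$ be a non-real cubic field, with real embedding $z\mapsto z_\R$, and let $L\subset K$ be a fractional ideal. It is a lattice in $K\otimes\R=\C\times\R$ and is dense in $\C$. Since $K\cap\R=\Q$, its subgroups of rank two are lattices in $\C$.

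A \emph{direction} is a surjective homomorphism $a:L\to\Z$ whose linear extension obeys $a(0,1)>0$. We put $L_a=\ker a$ and $E_a=\C/L_a$.

Let $\mathcal M$ be the field of meromorphic functions on $\C$. A \emph{module} is a finite dimensional $\mathcal M$-vector space $V$ with an action $\ell\mapsto T_\ell$ of $L$ such that $T_\ell(gf)=g(\cdot+\ell)T_\ell f$ for $g\in\mathcal M$. We use the standard facts that $H^1(L_a,\mathrm{GL}_n(\mathcal M))$ and $H^1(L_a,\mathcal M)$ are trivial. Thus $V$ has a basis in the space $V^a$ of $L_a$-invariants. On $V^a$ we write $T=T_\omega$, where $a(\omega)=1$. The matrix of $T$ is elliptic, so a module is the same as an equation \eqref{e-de}. The modular group acts by changing the direction.

Let $V_z$ be the space of germs of $V$ at $z$, and $\m$ the maximal ideal of the ring $\mathcal O_z$ of holomorphic germs. For a basis $(e_i)$ of $V$, let $V_z^\pm\subset V_z$ be the $\mathcal O_z$-lattice spanned by the $T_\ell e_i$, where $|\ell|\leq1$ and $\pm\ell_\R$ is large. This is independent of $\ell$ and of the basis. Indeed, the matrix of $T$ is regular and invertible at $z+j\omega$ for large $|j|$, and a change of basis is regular and invertible at all but finitely many points of a disc. Set
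\[
V_z^{\min}=V^+_z\cap V^-_z,\qquad V_z^{\max}=V^+_z+V^-_z,\qquad P^\pm_z=V^\pm_z/V^{\min}_z .
\]
These objects are $L$-equivariant, and $V_z^{\max}/V_z^{\min}=P^+_z\oplus P^-_z$. The finitely many $x\in\C/L$ with $V^+_x\neq V^-_x$ are called \emph{singular}. We put $P^+=\bigoplus_xP^+_x$.

A nonsingular module of rank one defines a line bundle on $E_a$ invariant under a translation of infinite order. This bundle has degree zero, so the module is a \emph{character}: it has a generator with $T_\ell e=\chi(\ell)e$, where $\chi\in\mathrm{Hom}(L,\C^\times)$. We call $V$ \emph{reduced} if no submodule and no quotient of $V$ is a character.

\subsection{Multipliers}\label{ss-mult}
Fix a unit $\ep$ with $0<\ep_\R<1$, and a square root $v$ of $\ep$. A \emph{Frobenius module} is a module with an additive bijection $\phi$ such that
\[
\phi(gf)=g(\ep\,\cdot)\,\phi f,\qquad \phi T_{\ep\ell}=T_\ell\phi .
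\]
Let $G_k=(\ep^k-1)^{-1}L/L$ be the group of fixed points of $\ep^k$. The periodic points form the group $K/L$, and the singular points are among them. If $x$ has an orbit of length $\deg x$, we write $\ep_x=\ep^{\deg x}$ and $v_x=v^{\deg x}$.

If $z$ represents $x\in G_k$, then $\phi^kT_{(1-\ep^k)z}$ acts on $V_z$ and preserves $V_z^\pm$. Let $t_k(x)$ be its trace on $V_z^{\min}/\m V_z^{\min}$. Its eigenvalues on this space for $k=\deg x$ are the \emph{multipliers} at $x$. If $\alpha$ runs over them, the eigenvalues on the jets of $V^{\min}_z$ are the $\alpha\ep_x^i$, $i\geq0$. Passing to another stable lattice changes the multipliers by powers of $\ep$.

A Frobenius module is \emph{integral} if its multipliers outside a finite set of points are algebraic units. It is \emph{pure} if these multipliers obey $|\iota\alpha|=1$ for every field automorphism $\iota$ of $\C$ extending the real embedding of $K$.

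Neither property changes if $(\ep,\phi)$ is replaced by a power. After such a replacement, $V$ has a $\phi$-stable filtration whose quotients, the \emph{constituents}, are irreducible under $L$. To see this, note that a power of $\phi$ preserves an isotypic component of the socle, and take an eigenvector in its multiplicity space.

If $M$ has rank one, its \emph{divisor} is $\Delta(x)=\dim P^-_x-\dim P^+_x$. We write its multiplier at $x$ as $\mu(x)v_x^{|\Delta(x)|}$. The eigenvalues on $M_x^\pm/\m M_x^\pm$ are then $\mu^\pm(x)=\mu(x)v_x^{\pm\Delta(x)}$, so $\mu$ is multiplicative under tensor products. We call $M$ \emph{normalized} if $\mu(0)=1$. This is achieved by multiplying $\phi$ by a constant.

\subsection{Hypergeometric integrals}\label{ss-hyp}
Let $\A$ be the space of families $u=(u_z)_{z\in\C}$, $u_z\in V_z$, whose coordinates in a basis of $V$ are holomorphic outside a closed discrete set. The cohomology of $V$ is
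\[
H(V)=\{u\in\A\,|\,T_\ell u-u\in V\text{ for all }\ell\}/(V+\A^L).
\]
No direction enters this definition, so $\phi$ acts on $H(V)$.

To compute it, fix a direction $a$. Choose a lift $\beta_x\in\C$ of each singular point, and give the point $\beta_x+\ell$ of $E_a$ the \emph{index} $j=a(\ell)$. Let $\E_c$ be the vector bundle on $E_a$ whose stalk at $z$ is $V_z^{\min}$, enlarged by $V_z^+$ if $j\geq1$ and by $V_z^-$ if $j\leq c$. Put $\E_c^1=\E_c+T\E_c$, so that $\E^1_c/\E_c=P^+$.

Call $f\in V^a$ \emph{admissible} if its germs lie in $V_z^{\max}$ for all $z$. The equation $u-Tu=f$ can then be solved along each orbit of $\omega$. Take for the $P^-$-component of $u$ that of $\sum_{j\geq0}T^jf$, and for its $P^+$-component that of $-\sum_{j<0}T^jf$. The class of $u$ is denoted by $[f]$.

\begin{lemma}\label{l-H}
Let $V$ be reduced and $c$ large. Then $H^0(\E_{-c})=H^1(\E_c)=0$, and there is an exact sequence
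\[
0\to H^0(\E_c)\xrightarrow{1-T}H^0(\E_c^1)\to H(V)\to0 .
\]
In particular $\dim H(V)=\dim P^+$.
\end{lemma}

\begin{proof}
The space $\bigcap_cH^0(\E_{-c})$ is finite dimensional and stable under $T^{-1}$. An eigenvector would span a character, so this space is zero. The same argument for $V^*$, with Serre duality, gives $H^1(\E_c)=0$.

Every class has an $L_a$-invariant representative. Since $H^1(\E_c)=0$, it has one in $\prod_z\E_{c,z}$, and then $u-Tu\in H^0(\E^1_c)$. The elements of $\A^L$ lie in $\prod_z V_z^{\min}$, which identifies the kernel. Finally $1-T$ is injective because $V^L=0$.
\end{proof}

For $g\in V_z^{\max}$ and $f^*\in(V^*)_z^{\max}$, write $g=g^++g^-$ with $g^\pm\in V_z^\pm$, and set $\res_z^\pm(g,f^*)=\res_z(g^\pm,f^*)\,dz$. An admissible $f^*\in(V^*)^a$ defines the linear form $\langle u|f^*\rangle=\sum_{z\in E_a}\res_z(u,f^*)\,dz$ on $H(V)$. Explicitly,
\begin{equation}\label{e-aa}
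\langle[f]|f^*\rangle=\sum_{z\in E_a}\Bigl(\sum_{j\geq0}\res_z^-(T^jf,f^*)-\sum_{j<0}\res^+_z(T^jf,f^*)\Bigr).
\end{equation}

Now let $b\neq a$ be a second direction. Write $L_a\cap L_b=\Z\gamma$ and $L_a=\Z\gamma+\Z\tau$, with $\mathrm{Im}(\tau/\gamma)>0$ and $r=b(\tau)>0$. We call $\mathrm{Im}(z/\gamma)$ the height of $z$. On $K$ it is a positive multiple of $b/b(0,1)-a/a(0,1)$.

Let $C$ be a generic circle of constant height in $\C/\Z\gamma$, oriented along $\gamma$. For any $T_\gamma$-invariant representative $u$,
\[
\langle u|f^*\rangle=\sum_{z\text{ between }C\text{ and }C+\tau}\res_z(u,f^*)\,dz+\frac1{2\pi i}\int_C(T_\tau u-u,f^*)\,dz,
\]
because the right-hand side vanishes on $\A^L$ and, by Cauchy's theorem, for $u\in V$. Apply this to the class of an admissible $g\in V^b$, on which $T_\tau$ acts as $T^r$. We obtain
\begin{equation}\label{e-ab}
\begin{gathered}
\langle[g]|f^*\rangle=\sum_{j=0}^{r-1}I(T^jg,f^*),\\
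I=\sum_{z\text{ above }C}\res^-_z-\sum_{z\text{ below }C}\res_z^+-\frac1{2\pi i}\int_C .
\end{gathered}
\end{equation}
The sums are finite. Since $\phi$ maps $V^a$ to $V^{a\circ\ep}$, the matrix of $\phi$ on $H(V)$ is a matrix of integrals \eqref{e-ab} times the inverse of a matrix of residues \eqref{e-aa}.

In rank one, $-2\pi iI$ is the integral over a contour separating two families of poles. Suppose for instance that $r=1$, and rescale so that $\gamma=1$ and $L_b=\Z+\Z p$ with $\mathrm{Im}\,p>0$. Lift the divisor to $\sum(\alpha_i)-\sum(\beta_i)$ with $\sum\alpha_i=\sum\beta_i$. Then the integral is
\begin{equation}\label{e-int}
\int\prod_i\frac{\Gamma(z-\alpha_i,\tau,p)}{\Gamma(z-\beta_i,\tau,p)}\;w(z)\,w^\vee(z)\,dz,
\end{equation}
where $w$ and $w^\vee$ change by constant factors under the periods $1,\tau$ and $1,p$, respectively. This is the balanced form of the one-dimensional kernel of the heat operator of \cite{FV1}, and \eqref{e-aa} takes the place of the Shapovalov form.

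\subsection{The results}
We treat $1/(z;q)_\infty=\sum_iz^i/(q;q)_i$ as a formal power series, where $(z;q)_i=\prod_{0\leq j<i}(1-zq^j)$. Set $\LL(V,t)=\det(1-vt\phi\,|\,H(V))$.

\begin{thm}\label{t-trace}
Let $V$ be a reduced Frobenius module. Then, for $k\geq1$,
\[
\tr(\phi^k|H(V))=\frac1{\ep^k-1}\sum_{x\in G_k}t_k(x),\qquad\det(\phi|H(V))=\det(\phi|P^+).
\]
With $x$ running over orbits and $\alpha$ over the multipliers at $x$,
\[
\LL(V,t)=\prod_{x,\alpha}\frac1{(v_x\alpha t^{\deg x};\ep_x)_\infty}=\det(-vt\phi|P^+)\,\LL(V^*,1/t).
\]
\end{thm}

\begin{thm}\label{t-three}
Let $V$ be a Frobenius module of rank at most three, irreducible under $L$, and scale $\phi$ so that $\det V$ is normalized. Then all multipliers of $V$ are algebraic units.
\end{thm}

\begin{thm}\label{t-RH}
Let $V$ be a reduced Frobenius module of any rank, and let $\lambda$ be an eigenvalue of $\phi$ on $H(V)$.
\begin{enumerate}
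\item[(i)] If $V$ is integral, then $\lambda$ is an algebraic unit.
\item[(ii)] If $V$ is pure, then $|\iota\lambda|=\ep_\R^{-1/2}$ for every $\iota$ extending the real embedding.
\end{enumerate}
Both hypotheses hold for normalized modules of rank one.
\end{thm}

The integrals obey a new difference equation in their parameters, and the theorem can be applied to it again. See Corollary \ref{c-iter}.

\medskip
\noindent{\it Example.} Let $\ep^3+\ep^2=1$ and $L=\Z[\ep]$. Then $G_1=G_2=G_3=0$ and $|G_4|=5$. Let $M$ be the normalized module whose divisor is the sum of the four nonzero points of $G_4$ minus $4(0)$. Since $1-\ep=\ep^5$, $1-\ep^2=\ep^3$ and $1-\ep^3=\ep^2$, Theorem \ref{t-trace} gives the characteristic polynomial of a $4\times4$ matrix of integrals:
\[
\LL(M,t)=1+v^{-5}t+v^{-6}t^2+v^{-5}t^3+t^4 .
\]
At the real place, with $v>0$, its roots have $t+1/t\approx-0.176$ and $-1.844$. They lie on the unit circle, in agreement with Theorem \ref{t-RH}.

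\section{The trace formula}\label{s-3}

In this section we prove Theorem \ref{t-trace} and Theorem \ref{t-RH}(i).

\subsection{The Cauchy kernel}
Take $c$ as in Lemma \ref{l-H}. By the K\"unneth formula, $H^1(\E_c\boxtimes\E^*_{-c})=0$. So this bundle has a section $s(x,y)$ whose only singularity is a simple pole $1/(x-y)$ on the diagonal. The pole cancels in
\begin{equation}\label{e-s}
(T\otimes T)s-s=\sum_if_i\otimes f_i^*,
\end{equation}
where $f_i\in H^0(\E_c^1)$ and $f_i^*\in H^0(\E^*_{-c}+T\E^*_{-c})$.

For $L_a$-invariant $u\in\A$ let $\Pi u(x)=\sum_y\res_ys(x,y)u(y)\,dy$. By the residue theorem $\Pi$ is a projection onto $V^a$. It kills $\prod_z\E_{-c,z}$, and $u-\Pi u\in\prod_z\E_{c,z}$.

Put $\Pi'=T\Pi T^{-1}$. If $u-Tu\in V$ and $u_1=u-\Pi u$, then $u_1-Tu_1=\Pi'u_1=(\Pi'-\Pi)u$. Hence, in $H(V)$,
\begin{equation}\label{e-id}
u=\sum_i\langle u|f_i^*\rangle\,[f_i].
\end{equation}

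\subsection{The trace}
Here we allow any unit $\ep\neq1$ with $\ep_\R>0$, so it is enough to compute $\tr\phi$. Let $b=a\circ\ep$. Let $s_{j,j'}(z)$ be the contraction of $(\phi T^j\otimes T^{j'})s$ at $x=y=z$. Then $T_\ell s_{j,j'}=s_{j+b(\ell),j'+a(\ell)}$. By \eqref{e-ab}, \eqref{e-s} and \eqref{e-id},
\[
\tr\phi=\sum_{j=0}^{r-1}\sum_iI(\phi T^jf_i,f_i^*),\qquad\sum_i(\phi T^jf_i,f_i^*)=s_{j+1,1}-s_{j,0}.
\]
We extend $I$ to the individual functions $s_{j,j'}$, so that the sum telescopes.

Their poles lie in $K$. Put $J=b(z)+j$ and $J'=a(z)+j'$. For fixed $j,j'$ the height of $z$ is an increasing affine function of $J-\ep_\R J'$. The diagonal pole of $s$ contributes exactly when $z$ represents a point of $G_1$ and $J=J'$.

Suppose first that $\ep_\R<1$. At such a point subtract from $s$ the local kernel $\sum e_i(x)\otimes e_i^*(y)/(x-y)$, where $(e_i)$ is a basis of $V^{\min}$. This kernel contributes the residue $\rho^0=t_1(z)/(\ep-1)$. At other points put $\rho^0=0$. What is left of $s$ is a germ in $V^{\max}\boxtimes(V^{\min})^*$, so its residue splits as $\rho^++\rho^-$, as in \ref{ss-hyp}.

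By the definition of $\E_{\pm c}$, there is a constant $c'$ such that $\rho^+$ is supported in
\[
\{J\geq-c',\ J'\leq c'\}\cup\{J=J'\geq-c'\},
\]
and $\rho^-$ in the opposite set. Let $\theta(J')=1$ for $J'\leq0$ and $\theta(J')=0$ otherwise. Then the sums in
\[
I(s_{j,j'})=\sum_{\text{above }C}(\rho^-+\theta\rho^0)-\sum_{\text{below }C}(\rho^++(1-\theta)\rho^0)-\frac1{2\pi i}\int_Cs_{j,j'}\,dz
\]
are finite, and the result does not depend on $C$. It therefore depends only on the class of $(j,j')$ in the finite group $\Z^2/(b,a)(L)$. The pairs $(j,0)$, $0\leq j<r$, represent this group, and so do the pairs $(j+1,1)$. Thus
\[
0=\sum_{j=0}^{r-1}\bigl(I(s_{j+1,1})-I(s_{j,0})\bigr)=\tr\phi+\sum_{j,z}\bigl(\theta(J'+1)-\theta(J')\bigr)\rho^0 .
\]
Each point of $G_1$ gives exactly one pair $(j,z)$ with $-1<J=J'\leq0$. This proves the trace formula.

If $\ep_\R>1$, the height decreases along the line $J=J'$. We then use a basis of $V^{\max}$ for the local kernel, which replaces the half-line in the support of $\rho^+$ by $\{J=J'\leq c'\}$. We also replace $\theta$ by $1-\theta$. The same computation shows that $\tr\phi$ is $1/(1-\ep)$ times the sum of the traces on the spaces $V_x^{\max}/\m V_x^{\max}$.

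Return to $\ep_\R<1$. Applying the two cases to $\ep^k$ and $\ep^{-k}$ and taking logarithms, we get the Euler product and
\begin{equation}\label{e-dual}
\det(1-t(v\phi)^{-1}|H(V))=\LL(V^*,t).
\end{equation}
The functional equation will follow from the formula for the determinant.

\subsection{The determinant}
Let $\mathbf e$ be the exterior product of a basis of $H^0(\E_c)$. Define an isomorphism $\delta_a:\det H(V)\to\det P^+$ by the rule that the class of $\mathbf h$ goes to the class of $\mathbf r$ when
\[
(1-T)\mathbf e\wedge\mathbf h=\mathbf e\wedge\mathbf r\quad\text{in }\det H^0(\E_c^1).
\]

This does not depend on $c$ or on the lifts. It is enough to enlarge the bundle by one step on one orbit. Let $\mathbf s$ be the exterior product of the new sections. If we add a copy of $P^-_x$, then $T$ maps the new sections into the old $H^0(\E^1_c)$, and nothing changes. If we add a copy of $P^+_x$, write $\mathbf r=\mathbf s\wedge\mathbf r'$ and use
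\[
(1-T)\mathbf s\wedge\mathbf e\wedge\mathbf s\wedge\mathbf r'=\mathbf s\wedge\mathbf e\wedge T\mathbf s\wedge\mathbf r'.
\]

We claim that $\delta_a=\delta_b$ for any two directions. Since $\phi$ transports $\delta_a$ to $\delta_{a\circ\ep}$, this will finish the proof.

Let $d(\chi)$ be the ratio $\delta_a/\delta_b$ for $V\otimes\chi$. Locally in $\chi$ one value of $c$ works, and $s$ can be chosen holomorphically. So $d$ is holomorphic on $\mathrm{Hom}(L,\C^\times)$, by \eqref{e-ab} and \eqref{e-id}. For $\kappa\in\C$, the characters $\chi$ and $\ell\mapsto\chi(\ell)e^{\kappa\ell}$ give isomorphic modules. The Laurent expansion of $d$ then shows that $d$ is constant. We evaluate it in a limit.

Rescale so that $\gamma=1$, and write $L_b=\Z+\Z p$ with $\mathrm{Im}\,p>0$. Then $r\ell\equiv b(\ell)\tau-a(\ell)p$ modulo $\Z$. Put $3\eta=\min(\mathrm{Im}\,\tau,\mathrm{Im}\,p)$, and take $C$ at a height between $\eta/r$ and $2\eta/r$. Use the same lifts $\beta_x$ for $a$ and $b$. By density we may assume $r|\mathrm{Im}\,\beta_x|<\eta'$, with $\eta'$ as small as we wish.

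Let $\chi(\ell)=e^{2\pi inp\,a(\ell)}$, with an integer $n\to\infty$. In the direction $a$, the twist multiplies $T$ by $e^{2\pi inp}$ and leaves $f_i,f_i^*$ unchanged. In the direction $b$, it multiplies invariant vectors by $e^{2\pi inrz}$ and $T$ by $e^{2\pi in\tau}$. So in both directions $1-T$ is exponentially close to $1$.

Let $g$ be a fixed section of the bundle $\E_c^1$ of the direction $b$. Then $[e^{2\pi inrz}g]=[f]$, where
\[
f=\sum_if_i\sum_{j=0}^{r-1}I\bigl(e^{2\pi in(rz+j\tau)}T^jg,f^*_i\bigr).
\]
A term $\res_z^+$ at $z=\beta_x+\ell$ vanishes unless $J=b(\ell)+j\geq0$ and $J'=a(\ell)\leq0$. Moreover $rz+j\tau\equiv r\beta_x+J\tau-J'p$. Hence all terms are $O(e^{-2\pi n\eta})$, except the $\res^+_z$ with $z=\beta_x$ and $j=0$.

These last terms add up to $(\Pi-\Pi')w$. Here $w$ is supported at the $\beta_x$, has values in $V^+$, and represents the $P^+$-component of $e^{2\pi inrz}g$. We have $\Pi'w=0$ and $\Pi w\equiv w$ modulo $\E_c$. So $f$ and $e^{2\pi inrz}g$ have the same image in $P^+$, up to $O(e^{-2\pi n\eta})$.

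Multiplication by $e^{\pm2\pi inrz}$ on $P^+$ has norm $O(e^{2\pi n\eta'})$. For $\eta'$ small compared with $\eta/\dim P^+$, it follows that $d(\chi)\to1$. Theorem \ref{t-trace} is proved. \qed

\subsection{Integrality of the eigenvalues}
A complex number is an algebraic unit if and only if it has absolute value one for every non-archimedean absolute value on $\C$. So Theorem \ref{t-RH}(i) follows from \eqref{e-dual} and the next lemma, applied to $V$ and $V^*$.

\begin{lemma}\label{l-fatou}
Fix a non-archimedean absolute value on $\C$, and let $V$ be a reduced Frobenius module. If the multipliers outside a finite set have absolute value at most one, so do the eigenvalues of $\phi$ on $H(V)$.
\end{lemma}

\begin{proof}
We have $\LL(V,t)/\LL(V,\ep t)=\prod_{x,\alpha}(1-v_x\alpha t^{\deg x})^{-1}$. Remove the exceptional factors. The resulting rational function and its inverse have integral Taylor coefficients, so it has no zero or pole in the disc $|t|<1$.

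The polynomials $\LL(V,t)$ and $\LL(V,\ep t)$ have equally many zeros in this disc. Hence the removed factors have none. The zeros of $\LL(V,t)$ in the disc therefore form a finite set stable under multiplication by $\ep$, and this set is empty.
\end{proof}

\section{Modules of rank one}\label{s-4}

The aim of this section is the following statement. Proposition \ref{p-compl}, proved on the way, is used again in Sect.~\ref{s-5}.

\begin{proposition}\label{p-one}
For a normalized Frobenius module of rank one, every $\mu(x)$ is an algebraic unit, and $|\iota\mu(x)|=1$ for all $\iota$ extending the real embedding.
\end{proposition}

\subsection{A pairing of divisors}\label{ss-pair}
Divisors are now $\ep$-invariant divisors on $K/L$, written as sums $D=\sum D_xx$ over orbits. Put $\#D=\sum D_x$. The class of $D$ in $\mathrm{Cl}=\Z\oplus G_1$ consists of its degree and the sum of its points. We often write $D$ for its class. Divisors of class zero are \emph{principal}, and $|\nu|$ is the finite set of effective divisors of class $\nu$. We extend $\mu$ multiplicatively to divisors.

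If $Te=Re$ with $e\in M^a$, the divisor of $M$ is the image of the divisor of $R$. It is therefore principal, and every principal divisor occurs. If it is invariant, the pull-back of $M$ by $\ep$ is a twist of $M$ by a character. As $\chi\mapsto\chi\circ(\ep-1)$ is onto, some twist of $M$ is a Frobenius module.

On a character we have $\phi e=Ce^{\kappa z}e$, and multiplying $e$ by an exponential makes $\kappa=0$. Then $\chi$ is trivial on $(\ep-1)L$. It follows that the functions $\mu$ of Frobenius modules with zero divisor are exactly the characters of $\mathrm{Cl}$.

Choose a Frobenius module for each element of a basis of the group of principal divisors. Tensor products give functions $\mu_\Delta$ depending multiplicatively on $\Delta$. Let $\Delta=A-B\neq0$, with $A,B$ effective and disjoint. Then
\[
\det(-v\phi|P^+)=(-1)^{\#B}\mu_\Delta(B).
\]
Applying the functional equation twice gives $\mu_\Delta(\Delta)=(-1)^{\#\Delta}$.

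So $(-1)^{\#\Delta\#\Delta'}\mu_\Delta(\Delta')$ is an alternating form on principal divisors. It extends to all divisors, because $\C^\times$ is divisible. Restoring the sign, we get a bimultiplicative pairing with
\[
\langle D,D'\rangle\langle D',D\rangle=1,\qquad\langle D,D\rangle=(-1)^{\#D}.
\]
For principal $\Delta$, the function $\langle\Delta,\cdot\rangle$ is the function $\mu$ of a Frobenius module with divisor $\Delta$. On two principal divisors the pairing is independent of all choices.

For effective divisors set
\begin{gather*}
m(D)=\prod_x\frac{v_x^{D_x}}{(\ep_x;\ep_x)_{D_x}},\qquad\{A,B\}=\langle A,B\rangle\prod_xv_x^{A_xB_x},\\
\LL_{A,B}(t)=\sum_{U\geq0}m(U)\{A,U\}\{U,B\}\,t^U .
\end{gather*}
Here $t^U$ is the class of $U$ in the group ring of $\mathrm{Cl}$. Let $A,B$ be disjoint, nonzero and of the same class. Theorem \ref{t-trace}, applied to all twists by characters of $G_1$, shows that $\LL_{A,B}$ is a polynomial and that
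\begin{equation}\label{e-fe}
\LL_{A,B}(t)=\langle A,B\rangle\,t^A\LL_{B,A}(1/t).
\end{equation}

The series $\zeta(t)=\LL_{0,0}(t)$ is computed from its Euler product. At a nontrivial character of $G_1$ it equals $1$, since $1+\dots+\ep^{k-1}$ maps $G_k$ onto $G_1$. At the trivial character we use
\begin{equation}\label{e-G}
\frac{v^k|G_k|}{1-\ep^k}=v^k+v^{-k}-(v\ep')^k-(v\ep'')^k,
\end{equation}
where $\ep',\ep''$ are the conjugates of $\ep$. The result is
\[
\zeta(t)=1+\sum_{\deg\nu>0}\zeta_{\deg\nu}\,t^\nu,\qquad\zeta_n=\frac v{1-\ep}\,\frac{v^n-v^{-n}}{v-v^{-1}}.
\]
Consequently
\begin{equation}\label{e-pole}
\zeta(t)-\zeta(1/t)=\zeta_1^2\bigl(\delta_-(t)-\delta_+(t)\bigr),\qquad\delta_\pm(t)=\sum_{\nu\in\mathrm{Cl}}v^{\pm\deg\nu}t^\nu .
\end{equation}
Note that $t^\nu\delta_\pm=v^{\mp\deg\nu}\delta_\pm$.

\subsection{Two identities}
We need to allow $A$ and $B$ to overlap. Let $\pr(n_0,\dots,n_l)$ be the probability that the composition of random linear maps $\mathbb F_q^{n_0}\to\dots\to\mathbb F_q^{n_l}$ is zero. It is a Laurent polynomial in $q$. For divisors, $\pr$ is the product over orbits $x$ of these polynomials at $q=\ep_x$.

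For a moment let $q=v^2$ be a variable and $m_u=v^u/(q;q)_u$. Given $c,c'\geq0$, put $n=|c-c'|$, $k=\min(c,c')$ and
\[
F_k(z)=\prod_{0\leq i<k}(1-v^{1+n+2i}z),\qquad F^*_k(z)=\prod_{0\leq i<k}(1-v^{-1-n-2i}z).
\]
Then $F_k(z)=(-z)^kv^{cc'}F_k^*(1/z)$, and
\begin{equation}\label{e-loc}
\begin{aligned}
\sum_um_uv^{(c+c')u}z^u&=\frac{F_k(z)}{(v^{1+n}z;q)_\infty},\\
\sum_um_uv^{(c+c')u}\pr(c,u,c')z^u&=\frac{F^*_k(z)}{(v^{1+n}z;q)_\infty}.
\end{aligned}
\end{equation}
The first formula is clear. For the second assume $c\leq c'$, and sort by the rank $j$ of the first map:
\[
\pr(c,u,c')=\sum_jN_j(c,u)\,q^{-cu-jc'},\qquad N_j(c,u)=\binom cj_q\prod_{0\leq i<j}(q^u-q^i).
\]
Sum over $u$, and then over $j$ by the $q$-binomial theorem. Since $N_j$ is symmetric, we also see that $\pr(c,u,c')$ is, for fixed $u$, a Laurent polynomial in $q,q^c,q^{c'}$ over $\Z$.

\begin{proposition}\label{p-flip}
If $A,B$ are effective of class $\xi$, then
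\begin{multline*}
\sum_{U\in|\nu|}m(U)\{A,U\}\{U,B\}\\
=\{A,B\}\sum_{U\in|\xi-\nu|}m(U)\{B,U\}\{U,A\}\pr(B,U,A)+\kappa\,\frac{\delta_{A,B}}{m(A)},
\end{multline*}
where $\kappa\in\Z[v^{\pm1},(1-\ep)^{-1}]$ depends only on $\deg\xi$ and $\deg\nu$.
\end{proposition}

\begin{proof}
Write $A=A_0+C$ and $B=B_0+C$, with $A_0,B_0$ disjoint. By \eqref{e-loc},
\[
\LL_{A,B}(t)=\LL_{A_0,B_0}(t)\prod_xF_{C_x}(\langle A-B,x\rangle t^x).
\]
If $A\neq B$, apply \eqref{e-fe}, the relation between $F$ and $F^*$, and the second formula \eqref{e-loc}. The sign $(-1)^{\#C}$ that appears is $\langle C,C\rangle$.

If $A=B$, the same computation leaves the extra term $(\zeta(t)-\zeta(1/t))\prod_x F_{A_x}(t^x)$. For $A\neq0$ it equals $\zeta_1^2v^{\deg A}\delta_-(t)/m(A)$, by \eqref{e-pole}. For $A=0$ it gives $\kappa=\zeta_{\deg\nu}$.
\end{proof}

The second identity is a completeness relation. Define
\begin{multline*}
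Z_{\nu,\nu'}(D,D')=\sum_{A\in|\nu|,\,B\in|\nu'|}m(A)m(B)\pr(D,B,D',A)\\
\times\{D',A\}\{A,D\}\{D,B\}\{B,D'\}.
\end{multline*}

\begin{proposition}\label{p-compl}
Let $\xi,\nu,\nu'$ have degrees $N,d,d'$, with $0<d<N$, $0<d'\leq N$ and $\nu'\neq\xi$. Then, for $D,D'\in|\xi|$,
\[
Z_{\nu,\nu'}(D,D')-Z_{\xi-\nu',\xi-\nu}(D,D')=\zeta_1^2\,\zeta_{d+d'-N}\,\frac{\delta_{D,D'}}{m(D)}.
\]
\end{proposition}

\begin{proof}
Consider pairs of maps $\mathbb F_q^c\to\mathbb F_q^j\to\mathbb F_q^{c'}$ with a given composition of rank $l$. Splitting off the part on which the composition is invertible, we see that their number is $|\mathrm{GL}_j|/|\mathrm{GL}_{j-l}|$ times the number of pairs with zero composition in dimensions $c-l,j-l,c'-l$. With \eqref{e-loc} this gives
\begin{gather*}
\sum_{i,j}m_im_jv^{(c+c')(i+j)}\pr(c,j,c',i)z^iw^j=\frac{Q(z,w)}{(v^{1+n}z;q)_\infty(v^{1+n}w;q)_\infty},\\
Q(z,w)=\sum_{l=0}^k(-w)^lv^{l^2-l(c+c')}N_l(c,c')F_{k-l}(z)F^*_{k-l}(w).
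\end{gather*}
Term by term, $Q(z,w)=(zw)^kQ(1/w,1/z)$. Let $Z(t,s)=\sum Z_{\nu,\nu'}t^\nu s^{\nu'}$. If $D\neq D'$, two applications of \eqref{e-fe} give $Z(t,s)=(ts)^\xi Z(1/s,1/t)$, which is the claim.

Let $D=D'$, so that $c=c'$. For a nontrivial additive character $\psi$ of $\mathbb F_q$, the number $\pr(c,j,c',i)$ is the mean of $\psi\circ\tr$ over cycles of four maps. Transposing the cycle shows that $Q$ is symmetric. At $z=1/v$ only the term $l=c$ survives. Hence
\[
Q(1/v,w)=Q(w,1/v)=w^c/m_c,\qquad Q(v,w)=Q(w,v)=v^c/m_c .
\]
Now $Z(t,s)-(ts)^\xi Z(1/s,1/t)$ is $\prod_xQ(t^x,s^x)$ times $\zeta(t)\zeta(s)-\zeta(1/t)\zeta(1/s)$. By \eqref{e-pole} it equals
\[
\frac{\zeta_1^2}{m(D)}\Bigl[\bigl(v^N\delta_-(t)-s^\xi\delta_+(t)\bigr)\zeta(s)+\bigl(v^N\delta_-(s)-t^\xi\delta_+(s)\bigr)\zeta(1/t)\Bigr].
\]
The coefficient of $t^\nu s^{\nu'}$ in the bracket is $v^{N-d}\zeta_{d'}-v^{d'}\zeta_{N-d}=\zeta_{d+d'-N}$.
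\end{proof}

We shall expand $Z$ according to the rank $C$ of the composition $B\to D'\to A$. If $\pr_C$ is the probability of this rank, then
\begin{equation}\label{e-exp}
\{A,D\}\{D,B\}\pr(D,B,D',A)=\sum_{C\leq A,B}\{A-C,D\}\{D,B-C\}\pr_C .
\end{equation}
For fixed $B$ and $C$, the formula for $N_j$ shows that $\pr_C$ is $m(A-C)/m(A)$ times a Laurent polynomial over $\Z$ in $v$, $\ep_x^{A_x}$ and $\ep_x^{D'_x}$, where $x$ runs over the support of $B$.

\subsection{A finite heat operator}
Assume that $|G_1|>1$. Call an orbit \emph{small} if it has degree at most two, and a divisor small if its orbits are. Let $\RR\subset\C$ be the ring generated by $v^{\pm1}$, by the $(1-\ep^j)^{-1}$ for $j\leq3$, and by the $\langle x,y\rangle$ for orbits of degree at most three. It is finitely generated.

\begin{proposition}\label{p-lattice}
If $\Delta$ is small and principal, then $\langle\Delta,D\rangle$ is integral over $\RR$ for every divisor $D$.
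\end{proposition}

We prove this by constructing a lattice stable under multiplication by $\langle\Delta,\cdot\rangle$. For $\xi,\lambda\in\mathrm{Cl}$ let $\mathcal F(\xi,\lambda)$ be a copy of the space of functions on $|\xi|$. We call $\deg\xi$ its degree and $\lambda$ its label. The operator
\[
\sK:\mathcal F(\xi,\lambda)\to\mathcal F(\lambda,\xi),\qquad\sK h(D)=\sum_{D'}\{D',D\}m(D')h(D'),
\]
plays the part of the integral operator. We also use
\begin{align*}
\sX_Ah(D)&=\{A,D\}h(D),&\sS_Ah(D)&=\frac{m(D-A)}{m(D)}h(D-A),\\
\sY_Ah(D)&=\{D,A\}h(D),&\sS^*_Ah(D)&=h(D+A),
\end{align*}
with $\sS_Ah(D)=0$ unless $D\geq A$. The operators $\sX_A$ and $\sY_A$ change the label by $A$ and $-A$, while $\sS_A$ and $\sS_A^*$ preserve it. We have
\[
\sK\sS_A=\sX_A\sK,\qquad\sS_A^*\sK=\sK\sY_A,\qquad1-\sX_x\sY_x=v_x\sS_x\sS_x^* .
\]

The letter $\sO$ denotes an element of the group generated by the $\sX_x,\sY_x$ with $x$ small. Such elements commute with $\sS_x,\sS_x^*$ ($x$ small) up to units of $\RR$. The letter $\sQ$ denotes a Laurent polynomial over $\RR$ in the operators $\sX_x\sY_x$ with $x$ small. For instance, $\sS_x^*\sS_x$ is of this kind.

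Proposition \ref{p-flip} says that $\sK^2=\sum_{U\in|\xi-\lambda|}m(U)\sK_U+\kappa$, where $\sK_U$ is $\sY_U\sK\sX_U$ with its kernel multiplied by $\pr(D,U,D')$. Let $A,B$ be small and effective, and suppose that $\nu=\xi+A-\lambda$ has degree at most three. Since $\sK\sX_A\sY_B\sK=\sS_B^*\sK^2\sS_A$, we obtain on $\mathcal F(\xi,\lambda)$
\begin{multline}\label{e-KK}
\sK\sX_A\sY_B\sK=\{A,B\}\sum_{U}m(U)\{B,U\}\{U,A\}\,\sX_A\sK_U\sY_B\\
+\sum\sX_A\sY_W\sQ\sK\sO+\sS_{A'}\sQ\sS^*_{B'} .
\end{multline}
The first sum is over the orbits $U\in|\nu|$ of degree three. The second is a finite sum with small $W\in|\nu|$. The divisors $A',B'$ are obtained from $A,B$ by removing their common part.

Define $\RR$-modules $\Lambda(\xi,\lambda)\subset\mathcal F(\xi,\lambda)$ by recursion on the degree, starting from $\Lambda(0,\lambda)=\RR$. In degree $N>0$, let $\Lambda$ be spanned by all $\sO\sK g$ and $\sS_xg$, where $g\in\Lambda$ has degree less than $N$ and $x$ is small. Write $\sS\Lambda$ for the span of the $\sS_xg$. Both $\Lambda$ and $\sS\Lambda$ are stable under all $\sO$. If $\deg\xi=N$ and $\deg\lambda=N-3$, put
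\[
\Lambda^0(\xi,\lambda)=\sum_{B\geq0,\ \deg B\leq2}\sY_B\sK\,\Lambda(\lambda+B,\xi).
\]

\begin{lemma}\label{l-lattice}
$\Lambda$ is stable under $\sK$ and under $\sS_x^*$ for small $x$. If $N=\deg\xi\geq1$ and $\deg\lambda=N-3$, then $\Lambda(\xi,\lambda)=\Lambda^0(\xi,\lambda)$.
\end{lemma}

\begin{proof}
We use induction on the degree $N$. For $N\leq1$ we have $\Lambda=\RR$, and the claims are clear. Let $N\geq2$. The commutation relations and the induction hypothesis give stability under $\sS_x^*$. Hence, in degree $N$, each $\sQ$ acts on $\Lambda/\sS\Lambda$ as a scalar in $\RR$.

\emph{Step 1: $\sS\Lambda\subset\Lambda^0$.} Apply Proposition \ref{p-compl} with $\deg\nu'=2$, $\nu'\neq\xi$ and $\nu=\lambda+\nu'$. The constant is $\zeta_1^3\in\RR^\times$. By \eqref{e-exp}, every $h\in\mathcal F(\xi,\lambda)$ is a sum of terms
\[
\sY_{B-C}\sK\,\sS_C^*\sQ\,(\sK\sX_B\sQ'h),\qquad C\leq B,\quad\deg B\leq2 .
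\]
If $h=\sS_xg$, the expression in parentheses has the form $\sX_x\sK\sQ''\sX_Bg$. It lies in $\Lambda$ by induction, which proves the claim. We also obtain a criterion: $h\in\Lambda(\xi,\lambda)$ lies in $\Lambda^0$ if $\sK\sX_Bh\in\Lambda$ whenever $\deg B\leq2$.

\emph{Step 2.} Let $F,W$ be small and effective with $\deg W\leq3$, and let $g\in\Lambda$ have degree less than $N$. Suppose that $h=\sX_F\sY_W\sK g$ has degree $N$ and a label of degree $N-3$. Then $h\in\Lambda^0$. Indeed, apply \eqref{e-KK} to $\sK\sX_{B+F}\sY_W\sK g$. Here $\deg\nu=\deg W+\deg B-3\leq2$. So the first sum is absent, and the other terms lie in $\Lambda$ by induction.

\emph{Step 3.} Let $U$ be an orbit of degree three and $F$ an effective divisor of degree two. Let $g\in\Lambda(\xi_1,\xi-U)$ with $\deg\xi_1=N-2$. We show that $\sX_F\sK_Ug\in\Lambda^0$.

Let $B,B'$ be effective of degree at most two, with $B-B'$ of class $\xi_1+F-\xi$. By Step 1,
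\[
\sX_{B'}^{-1}\sK\,\bigl(\sX_{B'+F}\sY_B\sK\sY_B^{-1}g\bigr)\in\Lambda^0 .
\]
Expand this by \eqref{e-KK}. The second sum lies in $\Lambda^0$ by Step 2. The last term raises the degree, so it lies in $\sS\Lambda$. Therefore
\[
\sum_{U'}\{B,U'\}\{U',B'\}\;m(U')\{U',F\}\,\sX_F\sK_{U'}g\in\Lambda^0,
\]
where $U'$ runs over the orbits of degree three in the class of $U$.

Now use Proposition \ref{p-compl} in degree three with $d=d'=2$, together with \eqref{e-exp}. It shows that the function $U'\mapsto\delta_{U,U'}$ is an $\RR$-linear combination of the functions $\{B,U'\}\{U',B'\}$. This proves the claim.

\emph{Step 4.} Let $F,F'$ be effective of degree two. We show that $\sX_F\sX_{F'}^{-1}$ preserves $\Lambda^0$. Modulo $\sS\Lambda$ we have $\sY_B\sK g\equiv\sX_{B+A}^{-1}\sK\sS_Ag$. So it suffices to treat $h=\sX_{B'}^{-1}\sK g$, with $\deg B'=2$ and $g$ of degree $N-1$.

The label of $\sX_{B'+F'}^{-1}g$ has degree $N-4$. By induction, $g$ is a sum of terms $\sX_{B'+F'}\sY_B\sK g'$ with $\deg B\leq2$. Apply \eqref{e-KK}, in which now $\deg\nu=\deg B+1\leq3$. It writes $\sX_F\sX_{F'}^{-1}h$ as a sum of terms covered by Steps 3, 2 and 1.

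\emph{Step 5.} The operators of Step 4 and the $\sX_x\sY_x$ generate all $\sO$ that preserve the degree of the label. So these preserve $\Lambda^0$. Every generator $\sO\sK g$ of $\Lambda(\xi,\lambda)$ can be written as $\sO'\sY_B\sK\sS_Ag$, with $\deg B=2$, with $\sS_Ag$ of degree $N-1$, and with such an $\sO'$. Thus $\Lambda=\Lambda^0$.

\emph{Step 6: stability under $\sK$.} Let $h\in\Lambda$ have degree $N$ and an arbitrary label $\lambda$. If $\deg\lambda>N$, then $\sK h\in\Lambda$ by definition. Otherwise, by Step 5, $h$ is a sum of terms $\sX_A\sY_B\sK g$ with $\deg A\leq3$, or of terms $\sY_{A+B}\sK g$. Here $A$ is a multiple of $(0)$, $\deg B\leq2$, and $g$ has degree less than $N$. In both cases \eqref{e-KK} applies to $\sK h$ with $\deg\nu\leq2$, and all its terms lie in $\Lambda$ by induction.
\end{proof}

\noindent{\it Proof of Proposition \ref{p-lattice}.} The operators $\sO$ permute the labels transitively. So, by Lemma \ref{l-lattice} and induction, each $\Lambda(\xi,\lambda)$ is a finitely generated $\RR$-module. It is stable under multiplication by $\langle\Delta,\cdot\rangle^{\pm1}$, up to factors that are powers of $v$. It contains a function $\sO\sK1$ without zeros. Evaluation at $D\in|\xi|$ therefore gives a nonzero finitely generated $\RR$-submodule of $\C$ that is stable under $\langle\Delta,D\rangle^{\pm1}$. \qed

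\subsection{Proof of Proposition \ref{p-one}}
After replacing $\ep$ by a power, a power of $\mu(x)$ has the form $u=\langle\Delta,\Delta'\rangle$, where $\Delta'$ is a principal multiple of $(x)-(0)$. Let $\f$ be a nonzero ideal annihilating the points of $\Delta$ and $\Delta'$. We may assume that $\ep\equiv1$ modulo $\f$, that $v\in K$, and that $|G_1|>1$.

For an integral ideal $\bb$ prime to $\f$, let $u(\bb)$ be the pairing of the images of $\Delta,\Delta'$ on $\C/\bb^{-1}L$. Multiplication by $\varpi\in1+\f$ transports modules, and it exchanges $V^+$ and $V^-$ when $\varpi_\R<0$. Hence
\begin{equation}\label{e-odd}
u(\varpi\bb)=u(\bb)^{\mathrm{sign}\,\varpi_\R}.
\end{equation}
In particular $u(\bb)$ depends only on the narrow ray class of $\bb$. Enlarge $\RR$ so that Proposition \ref{p-lattice} holds for one lattice $\bb^{-1}L$ from each class.

\emph{A congruence.} Let $p$ be a large prime with $(p)=\p\p'$, where $\p$ has degree one and $\p'$ degree two. Take an absolute value on $\C$ above $\p$ that is at most one on $\RR$. We claim that, in the residue field,
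\begin{equation}\label{e-cong}
u(\bb\p)\equiv u(\bb)^p .
\end{equation}
We may take $\bb=(1)$. Let $M$ be the module with $\mu=\langle\Delta,\cdot\rangle$. By Proposition \ref{p-lattice} all its multipliers have absolute value one.

Let $n$ be the order of $\ep$ modulo $\p$. As $\ep$ generates the residue field of $\p'$ and $n$ divides $p-1$, we have $\ep^n\not\equiv1$ modulo $\p'$. So the $p$-part of $G_n$ is cyclic. Let $y$ be a generator and $p^k$ its order. Then $|p^k|=|\ep^n-1|$.

By the trace formula and Lemma \ref{l-fatou} for $\ep^n$, the sum $\sum_{x\in G_n}\psi(x)t_n(x)$ is divisible by $p^k$ for every character $\psi$ of $G_n$. Invert the Fourier transform on the part of $G_n$ prime to $p$. We find that $\sum_jt_n(x+jy)\,h(\omega^j)$ is divisible by $p^k$ for every polynomial $h$ with integral coefficients, where $\omega$ is a primitive $p^k$-th root of unity. The choice
\[
h(X)=\frac{X^{p^k}-1}{(X-1)(X-\omega)}
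\]
shows that $t_n(x)-\omega^{-1}t_n(x+y)$ is divisible by $1-\omega$. Thus $t_n(x+y)\equiv t_n(x)$.

Let $\pi:\C/L\to\C/\p^{-1}L$ be the projection. The tensor product of the translates of $M$ by $\ker\pi$ is a Frobenius module for $\p^{-1}L$. Its divisor is $\pi_*\Delta$, and its function $\mu^+$ is $\mu^+\circ\pi^*$. For $x\in G_1$, the set $x+\ker\pi$ consists of $(p-1)/n$ orbits of length $n$ and the point $x$. Since $\ep^n\equiv1$, each of these orbits contributes a number congruent to $\mu^+(x)^n$. The product is congruent to $\mu^+(x)^p$. As $v^{p-1}\equiv1$, this proves \eqref{e-cong}.

\emph{Algebraicity.} Choose a transcendence basis $y_1,\dots,y_s$ in $\RR$. Then $\RR$ is integral over $\Z[y_1,\dots,y_s,1/F]$ for some polynomial $F\neq0$. For large $p$, extend any $p$-adic absolute value of $\overline\Q$ first by the Gauss norm in the $y_i$, and then to $\C$. The result is at most one on $\RR$.

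By \eqref{e-cong}, the residue of $u$ lies in a finite field. So $u$ cannot be one of the $y_i$, whatever the choice of basis. Hence $u$ is algebraic, and likewise every $u(\bb)$.

\emph{The Galois action.} Let $E$ be a Galois number field containing the $u(\bb)$ and the narrow ray class field $K(\f)$. Let $\sigma\in\mathrm{Gal}(E/K)$ be nontrivial on the Galois closure of $K$. By Chebotarev's theorem, $\sigma$ is the Frobenius element of infinitely many primes of $E$ above primes $\p$ of the type considered. So \eqref{e-cong} gives $\sigma u(\bb)=u(\bb\mathfrak c)$, where $\mathfrak c$ is the ray class of $\sigma$.

Such $\sigma$ generate $\mathrm{Gal}(E/K)$. Thus $u\in K(\f)$, and the same rule holds for all $\sigma$. By \eqref{e-odd}, the complex conjugation $\sigma_\R$ at the real place sends $u$ to $u^{-1}$. Hence $|\iota u|=1$.

\emph{Units.} We use the standard argument on norms in an Euler system \cite{Rub}. Fix a prime $\mathfrak q$ of $K$. Let $\varpi$ be a generator of a power of $\mathfrak q$ that is positive at the real place and congruent to $1$ modulo the part of $\f$ prime to $\mathfrak q$. Let $r$ be a large rational prime.

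By Kummer theory and Chebotarev's theorem there is a prime $\el$ of degree one with the following properties. Its Frobenius element in $K(\f)$ is $\sigma_\R$, and its norm is congruent to $1$ modulo $r$. Modulo $\el$, all units are $r$-th powers and $\varpi$ is not.

The Artin symbol of $\varpi$ at $\mathfrak q$ is the inverse of its symbol at $\el$. So it lies in $\mathrm{Gal}(K(\f\el)/K(\f))$ and has order divisible by $r$. The inertia group at $\mathfrak q$ has order prime to $r$. Therefore the residue degrees above $\mathfrak q$ in this extension are divisible by $r$.

Taking the product of translates as before gives
\[
u^{-2}=u(\el)/u=\prod_y\langle\Delta,\Delta'+y\rangle .
\]
Here $y$ runs over representatives of the nonzero $\ep$-orbits in $\el^{-1}L/L$, the divisor $\Delta'+y$ is the translate of $\Delta'$, and the pairing is taken for the least power of $\ep$ fixing $y$. By the Galois action for the modulus $\f\el$, this product is a norm from $K(\f\el)$.

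So the valuations of $u^2$ above $\mathfrak q$ are divisible by every large prime $r$. They are therefore zero. \qed

\subsection{Remark}\label{ss-rem}
The algebraic units with absolute value one above the real place form a divisible group. From now on we choose the pairing of \ref{ss-pair} with values in this group.

\section{Modules of rank two and three}\label{s-5}

We prove Theorem \ref{t-three}. The functional equations of the twists of $V$ express data of degree $N$ through data of degree about $N/2$. This is incompatible with exponential growth.

\subsection{A bound for the coefficients}
Let $V$ have rank $n=2$ or $3$, and fix a non-archimedean absolute value on $\C$. By Proposition \ref{p-one}, the product of the multipliers at any point is a unit. Let $S_j\geq0$ be the maximum of $\bigl|\log|\alpha|\bigr|/\deg x$ over the multipliers at orbits with $\deg x\leq j$. We must show that $S=\sup_j S_j$ is zero.

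Choose $\eta\geq0$ such that $|(\ep_x;\ep_x)_i|\geq e^{-\eta i\deg x}$ for all $x$ and $i$. This is possible because $|1-\ep^i|\geq c_0|i|$ for some $c_0>0$. The same inequality shows that for $\ep^j$ in place of $\ep$ one can take $\eta=O(\log j)$ as $j\to\infty$. Define $f(D)$ by
\[
\sum_Df(D)\prod_xz_x^{D_x}=\prod_{x,\alpha}\frac1{(v_x\alpha z_x;\ep_x)_\infty}.
\]

\begin{lemma}\label{l-half}
There are constants $C,c$ such that, for $N=\deg D\geq3$,
\[
\log|f(D)|\leq C+3\eta N+(N/2+c)\,S_{N/2+c}.
\]
\end{lemma}

\begin{proof}
Let $A,B$ be effective divisors of the same class, and let $\psi$ be a character of $G_1$. Let $M$ be the module with divisor $A-B$ and $\mu=\psi\,\langle A-B,\cdot\rangle$. The module $U=V\otimes M$ is irreducible of rank greater than one, hence reduced. The series
\[
\Phi(t)=\sum_Df(D)\{A,D\}\{D,B\}\psi(D)\,t^{\deg D}
\]
is its Euler product, formed with the lattices
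\[
U'_x=\m^{\min(A_x,B_x)}\,V_x^{\min}\otimes M_x^{\min}\subset U_x^{\min}.
\]
Therefore $\Phi(t)=\LL(U,t)\det(1-vt\phi|Q)$, where $Q=\bigoplus_x U^{\min}_x/U'_x$.

By Theorem \ref{t-trace}, $\Phi$ is a polynomial with leading term $\det(-vt\phi\,|\bigoplus_x U^+_x/U'_x)$. Up to twists by units, the space $\bigoplus_x U_x^+/U'_x$ is an extension of $P^+(V)$ and of $\deg B$ spaces $V_x^+/\m V_x^+$. The latter contribute unit determinants. So $\Phi$ has degree $d=n\deg B+\dim P^+(V)$, and the absolute value of its leading coefficient $w$ does not depend on $A,B,\psi$. Moreover,
\[
w^{-1}t^d\Phi(1/t)=\LL(U^*,t)\det(1-t(v\phi)^{-1}|Q).
\]
By the Euler product, the coefficient of $t^j$ on the right has absolute value at most $e^{j(S_j+\eta)}$.

Let $k=\lfloor N/2\rfloor+1$ and $\deg B\leq k$. Since $n\leq3$, we have $d-N\leq N/2+c$ for a constant $c$. Averaging over $\psi$, we get for each class $\xi$ of degree $N$
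\[
\log\Bigl|\sum_{D\in|\xi|}f(D)\{A,D\}\{D,B\}\Bigr|\leq C+(N/2+c)(S_{N/2+c}+\eta).
\]

Now take Proposition \ref{p-compl} with $\nu=\nu'$ of degree $k$. Multiply it by $f(D)$, sum over $D$, and use \eqref{e-exp}. This writes $\zeta_1^2\zeta_{2k-N}f(D')/m(D')$ as a combination of the sums just estimated. By \ref{ss-rem} the coefficients have absolute value at most $e^{2k\eta}$. Finally $2k-N$ is $1$ or $2$, and $|m(D')|\leq e^{N\eta}$.
\end{proof}

\subsection{Proof of Theorem \ref{t-three}}
The lemma also holds for $V^*$, with the same numbers $S_j$.

Let $x$ be an orbit of degree $N$. Then $|\sum\alpha|\leq|f(x)|$. For at most three numbers whose product is a unit,
\[
\max_\alpha\max(|\alpha|,|\alpha|^{-1})=\max\bigl(1,|\textstyle\sum\alpha|,|\textstyle\sum\alpha^{-1}|\bigr).
\]
So for large $N$ the lemma gives $S_N\leq\max(S_{N-1},\frac23S_{N-1}+3\eta+1)$. Thus $S$ is finite.

Next fix any orbit $x$. The series $F(z)=\sum_if(ix)z^i$ satisfies
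\[
F(\ep_xz)=F(z)\prod_\alpha(1-v_x\alpha z).
\]
Comparing Gauss norms, we see that its radius of convergence is at most $1/|\alpha|$ for each $\alpha$. Applying the lemma to $D=ix$ with $i\to\infty$, for $V$ and for $V^*$, we get $S\leq3\eta+S/2$. That is, $S\leq6\eta$.

Finally replace $(\ep,\phi)$ by its $j$-th power. This multiplies $S$ by $j$, so $jS=O(\log j)$. Hence $S=0$. \qed

\section{The Riemann hypothesis}\label{s-6}

It remains to prove Theorem \ref{t-RH}(ii). Fix $\iota$. In this section, absolute values, real parts and complex conjugates of traces and eigenvalues are taken after applying $\iota$. Put $q=\ep_\R<1$. Passing to a square, we assume $\iota v=\sqrt q$. We place $H(V)$ in a family, and bound the generic member of the family by a positivity argument.

\subsection{Power sums}
Let $U$ be a Frobenius module, and let $Z$ be a finite set of periodic points containing the singular ones. Pass to a power of $\ep$ that fixes the points of $Z$ and for which $U$ has constituents. Then
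\begin{equation}\label{e-ps}
\frac{v^k}{1-\ep^k}\sum_{x\in G_k\setminus Z}t_k(x)=(v^{-k}+v^k)\sum_\gamma\gamma^k-\sum_\beta\beta^k .
\end{equation}
Here $\gamma$ runs over the multipliers at $0$ of those constituents that are trivial under $L$. The family of the $\beta$ consists of finitely many numbers together with the $v\ep^i\alpha$, $i\geq0$, where $\alpha$ is a multiplier of a constituent at a point of $Z$.

Indeed, for a reduced constituent this is the trace formula. For a trivial one it is \eqref{e-G}. For a nontrivial character the sum over $G_k$ vanishes.

The sign of the last term is what matters. If $\mathrm{Re}\sum\beta^k\leq CB^k$ for all $k$, then $|\beta|\leq B$ for all $\beta$. This follows by choosing $k$ so that the largest terms are nearly positive.

\begin{lemma}\label{l-A}
If the multipliers of $U$ have absolute value at most one outside a finite set, then they do so everywhere.
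\end{lemma}

\begin{proof}
Apply \eqref{e-ps} to $U^{\otimes j}$, with $Z$ containing the exceptional set. We have $|\gamma|\leq1$, and the left-hand side is $O(q^{-k/2})$. Hence $|\beta|\leq q^{-1/2}$.

Let $\alpha$ be a multiplier of $U$ at $x\in Z$. The graded pieces of $(U_x^{\min})^{\otimes j}$ are contained in the minimal lattices of the constituents. So $v\alpha^j$ is one of the $\beta$, and $|\alpha|^j\leq q^{-1}$. Let $j\to\infty$.
\end{proof}

The next criterion is a variant of Deligne's theorems on real sheaves and on zeros at the edge of the critical strip \cite[1.5, 2.1]{D}.

\begin{lemma}\label{l-B}
Let $F$ be a Frobenius module. Suppose that there are a finite set $Z$ and a constant $C$ such that, for all $k$,
\[
|\mathrm{Im}\,t_k(y)|\leq C\quad(y\in G_k\setminus Z),\qquad\sum_{y\in G_k\setminus Z}|t_k(y)|^2\leq C|G_k| .
\]
Then all multipliers of $F$ have absolute value at most one.
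\end{lemma}

\begin{proof}
By Lemma \ref{l-A} we may enlarge $Z$ and replace $F$ by the direct sum of its constituents $F_i$, of ranks $n_i$. By Proposition \ref{p-one}, the multiplier of $\det F_i$ at $y\notin Z$ has absolute value $\rho_i^{n_i\deg y}$ for some $\rho_i>0$. Let $\rho$ be the largest of $1$ and the $\rho_i$.

\emph{The poles.} Modules form a Tannakian category over $\C$, with fibre functor $V\mapsto V_y^+/\m V_y^+$ at a nonsingular fixed point $y$. So do Frobenius modules. The group attached to the Frobenius module $F$ is reductive.

Let $\gamma$ be a character of this group occurring in a tensor product of modules $F_i$ and $F_i^*$. On the radical it is a sum of weights of the factors. Averaging over the group of components replaces each weight by $\pm\det F_i/n_i$. A character that is trivial on the radical has finite order. So, for such a tensor product, each $|\gamma|$ in \eqref{e-ps} is the corresponding product of the $\rho_i^{\pm1}$.

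\emph{A first bound.} The hypothesis gives $\mathrm{Re}\,t_k^{2j}\geq\frac12|t_k|^{2j}-C_j$. Apply \eqref{e-ps} to $F^{\otimes2j}$. It gives first $|\beta|\leq\rho^{2j}q^{-1/2}$, and then $\sum_y|t_k(y)|^{2j}=O(\rho^{2jk}q^{-k})$ for sufficiently divisible $k$. Letting $k$ and then $j$ tend to infinity, we find that the multipliers at $y\notin Z$ have absolute value at most $\rho^{\deg y}$.

Suppose that $\rho>1$, and rescale $\phi$ so that $\rho$ becomes $1$. Write $F=F'\oplus F''$, where $F'$ is the sum of the $F_i$ with maximal $\rho_i$. Outside $Z$, the multipliers of $F'$ have absolute value one, and those of $F''$ at most one. By the second hypothesis, $t_k'+t_k''\to0$ in mean square.

\emph{Mean values.} Let $k\to\infty$ along a sequence that is eventually divisible by every integer. Choose it so that the arguments of $\beta^k$ and $\gamma^k$ tend to zero, for the countably many $\beta,\gamma$ belonging to tensor products of $F',F'^*,F''$. For a constituent $W$ of such a product, or a sum of constituents, the mean value of the trace on $G_k\setminus Z$ tends to
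\[
\nu(W)=\#\{\gamma:|\gamma|=1\}-\#\{\beta:|\beta|=q^{-1/2}\}.
\]
For $F''^{\otimes2}\otimes F'^{*\otimes2}$ all $|\gamma|$ are less than one, so $\nu\leq0$. But this number is also the limit of the mean of $|t'_k|^4$. Therefore $\nu(F'\otimes F'^*)=0$.

On the other hand, $\nu$ is a linear form on the representation ring of the Tannakian group of the $L$-module $F'$. It satisfies $\nu(1)=1$ and $\nu(X\otimes X^*)\geq0$ for virtual $X$. For irreducible $W\neq1$, the number $\nu(W)=\nu(W^*)$ is a nonpositive integer.

On a maximal compact subgroup, let a multiple of $|X|^2$ approximate the delta function at the identity. We obtain $\sum_{W\neq1}|\nu(W)|\dim W\leq1$. So there is at most one $W\neq1$ with $\nu(W)\neq0$, and it has rank one and order two. Such a $W$ has zero divisor. It is a nontrivial character, for which $\nu(W)=0$ after all. Hence $\nu(F'\otimes F'^*)\geq1$, a contradiction.
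\end{proof}

\subsection{Families of integrals}\label{ss-fam}
Let $V$ be a Frobenius module. Let $M_1,\dots,M_l$, $l\geq1$, be Frobenius modules of rank one with nonzero divisors, and let $n_1,\dots,n_l$ be distinct nonzero integers. Put
\[
U_y=V\otimes M_1(\cdot+n_1y)\otimes\dots\otimes M_l(\cdot+n_ly).
\]
Call $y$ \emph{good} if the singular sets of the factors are disjoint. This excludes finitely many classes modulo $L$, and $U_y$ is reduced for good $y$.

There are natural maps $U_{y+\ell}\to U_y$ and $\phi:U_{\ep y}\to U_y$. So for $y\in G_k$ the module $U_y$ is a Frobenius module for $\ep^k$.

\begin{proposition}\label{p-fam}
There is a Frobenius module $\HH$ in the variable $y$ that is nonsingular at good points and has fibre $H(U_y)$ there, with Frobenius map $v\phi$.
\end{proposition}

\begin{proof}
The tensor product of the translated bundles $\E_c$ of the factors is a vector bundle on $E_a\times\C$. For good $y$ it restricts to the bundle $\E_c$ of $U_y$. The same holds for $\E_c^1$ and for the dual bundles.

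The cokernel of $1-T$ on the direct images is a coherent sheaf on $\C$. Near a given good point and for large $c$, it is locally free and independent of $c$ and of the lifts. Its fibres at good points are then the spaces $H(U_y)$, by Lemma \ref{l-H}. By semicontinuity, one large $c$ serves for all good points outside a discrete set.

Let $\HH$ be the space of meromorphic sections of this sheaf. It is a module. For good $y$, a fixed basis of $\HH$ generates the lattices just described at all but finitely many points $y+\ell$ with $|\ell|\leq1$. Hence these lattices equal $\HH_y^\pm$.

Let $f,f^*$ be holomorphic families of sections of the bundles above. By \eqref{e-aa} and \eqref{e-ab}, $\langle\phi^k[f]|f^*\rangle$ extends to a meromorphic function of $y$ that is regular at good points. By \eqref{e-id}, the $f^*$ span the dual of each good fibre. So $v\phi$ acts on $\HH$ as claimed.
\end{proof}

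We now specialize. Let $V$ be reduced, and let $M$ be a Frobenius module of rank one with a nonzero divisor that avoids the singular points of $V$. Consider the family
\begin{equation}\label{e-U}
U_y=(V\otimes M^{-2})\otimes M(\cdot+y)\otimes M(\cdot-y).
\end{equation}
Its member at $y=0$ is $V$, but this point is not good.

\begin{lemma}\label{l-spec}
For the family \eqref{e-U}, every eigenvalue of $v\phi$ on $H(V)$ is a multiplier of $\HH$ at $0$.
\end{lemma}

\begin{proof}
Let $\E$ be the bundle $\E_0$ of $M$. Each of its stalks is $M^+_z$ or $M^-_z$. By the theorem of the square, $\E^{-2}\otimes\E(\cdot+y)\otimes\E(\cdot-y)$ has a section $g_y$ without zeros, holomorphic in $y$, with $g_0=1$. For admissible vectors $f$ of $V$ and $f^*$ of $V^*$, call the families $fg_y$ and $f^*g_y^{-1}$ \emph{special}.

The pairings \eqref{e-aa} and \eqref{e-ab} of two holomorphic families are regular at $y=0$ if one of the two is special. Indeed, a pole could only come from three singular points merging at a singular point of $M$. Near such a point, a special family lies in the $+$ lattices at all three points, or in the $-$ lattices at all three. So either the three $\res^+$ or the three $\res^-$ vanish. Only the total residue enters, and this is an integral over a fixed small circle. If both families are special, this integral vanishes at $y=0$, and we recover the pairing for $V$.

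Both $\HH$ and its dual have bases consisting of holomorphic families. The translates of these bases are again holomorphic families, and they span $\HH_0^\pm$ and the dual lattices. Therefore $[fg_y]\in\HH_0^{\min}$, and $f^*g_y^{-1}$ defines a linear form on $\HH_0^{\min}/\m\HH_0^{\min}$.

So $\langle(v\phi)^k[f]|f^*\rangle$ is, for all $k\geq0$, a fixed matrix coefficient of the $k$-th power of the Frobenius map on this space. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t-RH}(ii)}
We choose $M$ so that the kernel of the family \eqref{e-U} is nearly unitary. Let $\pi:\C/L\to\C/\frac12L$ be the projection. Take periodic points $w_1,w_2$ of the target whose difference has order two, and whose preimages are nonsingular for $V$. The divisor $\pi^*((w_1)-(w_2))$ is principal. Pass to a power of $\ep$ fixing its points, and let $M$ be a normalized module with this divisor.

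Let $\HH$ be attached to $V,M$ by \eqref{e-U}, and $\HH'$ to $V^*,M^{-1}$. We check the hypotheses of Lemma \ref{l-B} for $\HH\oplus\HH'$. By the trace formula, for good $y\in G_k$,
\[
t_k^{\HH}(y)=-\frac{v^k}{1-\ep^k}\sum_{x\in G_k}t_k^{V\otimes M^{-2}}(x)\,t_k^M(x+y)\,t_k^M(x-y).
\]
All summands are bounded, by Lemma \ref{l-A}. Apart from a bounded number of them, the summands for $\HH'$ are the complex conjugates of those for $\HH$. This gives the first hypothesis.

For the second, use the notation of \ref{ss-pair} for the lattice $\frac12L$ and the unit $\ep^k$. For $x,x'\in G_k$ put
\[
A=(w_1-\pi x)+(w_2-\pi x'),\qquad B=(w_2-\pi x)+(w_1-\pi x').
\]
The module $M(x+\cdot)\otimes M(x'+\cdot)^{-1}$ has divisor $\pi^*(A-B)$. Hence $\mu(x+y)/\mu(x'+y)$ equals $\langle A-B,(\pi y)\rangle$, up to a constant and a character of $y$. The character cancels in the product over $\pm y$. So, with $Y=(\pi y)+(-\pi y)$, the product $t^M_k(x+y)t^M_k(x-y)$ equals
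\[
\kappa_x(Y)=\{(w_1-\pi x),Y\}\{Y,(w_2-\pi x)\}
\]
up to a function of $x$ and a function of $y$, both of absolute value one.

The weights $m(Y)$ are positive. For these weights, the Gram matrix of the functions $\kappa_x$ on the class $(2,0)$ has entries
\[
\sum_{Y\in|(2,0)|}m(Y)\{A,Y\}\{Y,B\}.
\]
If $\pi x\neq\pi x'$, then $A$ and $B$ are disjoint. By \eqref{e-fe} the entry then vanishes unless $A$ has class $(2,0)$, in which case it has absolute value one. If $\pi x=\pi x'$, the entry is at most $\zeta_2=(1+q^k)/(1-q^k)$. So each row has at most $16$ nonzero entries, and the norm of the matrix is bounded independently of $k$.

For $Y=(\pi y)+(-\pi y)$ we have $m(Y)\geq q^k$, and each $Y$ comes from at most $16$ points $y$. Therefore
\[
\sum_{y\text{ good}}|t^\HH_k(y)|^2\leq C\sum_{x\in G_k}|t_k^{V\otimes M^{-2}}(x)|^2\leq C'|G_k| .
\]
The same holds for $\HH'$.

By Lemmas \ref{l-B} and \ref{l-spec}, the eigenvalues of $v\phi$ on $H(V)$ and on $H(V^*)$ have absolute value at most one. By \eqref{e-dual} the two sets are inverse to each other. So all these eigenvalues have absolute value one. \qed

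\medskip

Applying Theorem \ref{t-RH} to the fibres in Proposition \ref{p-fam}, we obtain the following.

\begin{corollary}\label{c-iter}
In the setting of Proposition \ref{p-fam}, suppose that $V$ is integral and pure and that the $M_i$ are normalized. Then $\HH$ is integral and pure. Hence both conclusions of Theorem \ref{t-RH} hold for every reduced Frobenius module obtained from normalized modules of rank one by tensor products, duals, subquotients and any number of these integral transforms.
\end{corollary}

\end{document}
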